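\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{corAB}{Corollary of Theorems A and B}
\newtheorem*{corBC}{Corollary of Theorems B and C}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\DC}{\mathcal D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{\bfseries The size of intersections of restricted digit sets in the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glasscock, Moreira, and Richter proved that fractal sets of integers in multiplicatively independent bases are transverse up to a factor of $N^\eps$. We sharpen their theorems for restricted digit Cantor sets, in any number of bases, whose Fourier $\ell^1$-codimensions sum to less than one. We obtain:
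\begin{itemize}
\item the intersection and sumset bounds with $(\log N)^\eps$ in place of $N^\eps$;
\item the exact order of magnitude of the intersection at infinitely many scales, for two coprime bases, for three when the digit $1$ is allowed, and for small digits in any number of large coprime bases; and
\item infinitely many $n$ for which $\binom{2n}{n}$ is coprime to any three given primes greater than $50$, or to any $d$ given primes that are large in terms of $d$.
\end{itemize}
The proofs combine Shmerkin's theorem on $L^q$-dimensions, the quantitative Subspace Theorem, and Baker's theorem through an entropy argument.
\end{abstract}

\section{Introduction}

Graham asked whether infinitely many central binomial coefficients are coprime to $105$. By Kummer's theorem, a prime $p$ fails to divide $\binom{2n}{n}$ exactly when every base-$p$ digit of $n$ is less than $p/2$. The question therefore concerns the intersection of three sets defined by digit restrictions. The expected answer comes from the principle that restrictions in unrelated bases behave like independent events; see Pomerance \cite{Po}.

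Transversality theorems from fractal geometry confirm one half of this principle. They show that the intersection is not much larger than predicted, but they do not produce any of its elements. In this paper we prove both halves for a large class of digit restrictions.

\subsection{Preview of the main results}

Let $\DC\subseteq\{0,\dots,r-1\}$. We always assume that $0\in\DC$ and $\gcd\DC=1$. The associated \emph{restricted digit Cantor set} $A$ consists of the non-negative integers whose base-$r$ digits all lie in $\DC$, and $\dim A=\log|\DC|/\log r$. Given such sets $A_1,\dots,A_d$ in bases $r_1,\dots,r_d$, where $d\geq2$, put
\[\gamma=\dim A_1+\cdots+\dim A_d-(d-1).\]
When $\gamma>0$, independence predicts about $N^\gamma$ common elements below $N$.

\begin{corAB}
Fix $d\geq2$ and $0<\delta\leq 1$. Let $r_1,\dots,r_d$ be pairwise coprime and sufficiently large in terms of $d$ and $\delta$, and let $A_k$ be the set of integers whose base-$r_k$ digits are all less than $\delta r_k$. Then
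\[\big|A_1\cap\cdots\cap A_d\cap[0,N)\big|\ll_\eps N^\gamma(\log N)^\eps\]
for all $N\geq2$, and the left-hand side is $\asymp N^\gamma$ for infinitely many $N$.
\end{corAB}

\begin{corBC}
For any three distinct primes $p_1,p_2,p_3>50$, infinitely many of the numbers $\binom{2n}n$ are coprime to $p_1p_2p_3$. The same holds for any $d$ distinct primes that exceed a constant depending only on $d$.
\end{corBC}

\subsection{History and context}

Furstenberg's conjectures on sums and intersections of $\times r$- and $\times s$-invariant subsets of $[0,1]$ were proved by Hochman and Shmerkin \cite{HS}, Shmerkin \cite{Sh}, and Wu \cite{Wu}. Glasscock, Moreira, and Richter \cite[Theorems B and C]{GMR} established integer analogues. For $d=2$ and $\gamma\geq0$, they bound the intersection by $N^{\gamma+\eps}$, and they leave open to what extent the factor $N^\eps$ is needed. Corso and Shmerkin \cite{CS} extended the real intersection theorem to any number of bases, with the same loss.

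Less is known about lower bounds. Erd\H os, Graham, Ruzsa, and Straus \cite{EGRS} found infinitely many integers with digits less than $D_k$ in base $r_k$, $k=1,2$, when $\sum_k(D_k-1)/(r_k-1)\geq1$. This settles Graham's problem for two odd primes. Bloom and Croot \cite[Conjecture 1]{BC} conjecture that $\gamma>0$ suffices for digit sets of this form, for every $d$. Improving on Croot, Mousavi, and Schmidt \cite{CMS}, they prove a version for large bases in which $\eps\log n$ digits of $n$ may violate the restrictions. For Graham's problem with three primes, their theorem applies above $10^{94}$.

Our Fourier-analytic hypothesis is of the kind used by Maynard \cite{Ma} and developed, under the name of Fourier $\ell^1$-dimension, by Yu \cite{Yu} and Chow, Varj\'u, and Yu \cite{CVY}. The use of Diophantine approximation against numbers with few non-zero digits in two bases goes back to Senge and Straus \cite{SS} and Stewart \cite{St}. The counting of sparse digit patterns is the argument of Erd\H os and Kahane; see \cite{PSS}.

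\subsection{Main results}

Let $p$ be a probability vector with support $\DC$, and put $\varphi(x)=\sum_ap(a)e(ax)$, where $e(x)=e^{2\pi ix}$. The \emph{$\ell^1$-codimension} of $p$ is
\[\kappa(p)=\liminf_{m\to\infty}\frac1{m\log r}\log\Big(r^m\int_0^1\prod_{0\leq i<m}|\varphi(r^ix)|\,dx\Big).\]
We write $\kappa(A)$ when $p$ is uniform. Put $\Lambda=\sup_x\sum_{0\leq j<r}|\varphi((x+j)/r)|$. Summing over one digit of $j$ at a time gives
\begin{equation}\label{Lambda}
\sum_{0\leq j<r^m}\ \prod_{0\leq i<m}\big|\varphi\big(r^{i-m}(x+j)\big)\big|\leq\Lambda^m.
\end{equation}
With Parseval's identity, this yields $1-\dim A\leq\kappa(p)\leq\log\Lambda/\log r$. For the uniform vector on $\{0,\dots,D-1\}$ we have $\Lambda\leq(r/D)(3+\ln r)$. Thus, for intervals of digits, the condition $\sum_k\kappa(A_k)<1$ approaches the condition $\gamma>0$ as the bases grow.

The bases are \emph{multiplicatively independent} if $\log r_1,\dots,\log r_d$ are linearly independent over $\Q$.

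\begin{Main}\label{A}
Suppose the bases are multiplicatively independent and $\sum_k\kappa(A_k)<1$. Let $\eps>0$, and let $I\subseteq\R\setminus\{0\}$ be compact. Uniformly in $N\geq2$, $\lambda_k\in I$, and $\tau_k\in\R$, the number of tuples $(a_k)\in\prod_k(A_k\cap[0,N))$ with
\[|(\lambda_ka_k+\tau_k)-(\lambda_da_d+\tau_d)|\leq1\qquad(1\leq k<d)\]
is $\ll N^\gamma(\log N)^\eps$. In particular,
\[\Big|\bigcap_k\big\lfloor\lambda_k(A_k\cap[0,N))+\tau_k\big\rfloor\Big|\ll N^\gamma(\log N)^\eps,\]
and if $d=2$, then for all $A_k'\subseteq A_k\cap[0,N)$,
\[\big|\lfloor\lambda_1A_1'+\lambda_2A_2'\rfloor\big|\gg\frac{|A_1'|\,|A_2'|}{N^\gamma(\log N)^\eps}.\]
\end{Main}

\begin{Main}\label{B}
Suppose the bases are pairwise coprime, $\sum_k\kappa(A_k)<1$, and one of the following holds:
\begin{enumerate}
\item[(i)] the numbers $1/\log r_k$ are linearly independent over $\Q$, as is automatic when $d=2$;
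\item[(ii)] $d=3$ and $1\in\DC_k$ for every $k$;
\item[(iii)] $\DC_k=\{0,\dots,D_k-1\}$, $D_k\geq r_k^{1-1/(6d^3)}$, and $r_k\geq r_0(d)$ for every $k$.
\end{enumerate}
Then there is a sequence $N_j\to\infty$ with $\log N_{j+1}/\log N_j\to1$ and
\[\big|A_1\cap\cdots\cap A_d\cap[0,N_j)\big|\asymp N_j^\gamma.\]
In particular, the mass dimension of $A_1\cap\cdots\cap A_d$ exists and equals $\gamma$. If $d=2$, then $A_1+A_2$ contains $\gg N_j$ consecutive integers of size $\ll N_j$.
\end{Main}

In case (iii), $r_0(d)$ depends only on $d$, and $\sum_k\kappa(A_k)<1$ holds automatically. Non-uniform weights give the conjecture of Bloom and Croot up to a factor of two in the digit bounds.

\begin{Main}\label{C}
Let $d\in\{2,3\}$, let $r_1,\dots,r_d$ be pairwise coprime, and let $1\leq D_k\leq r_k$ be integers with
\[\sum_k\frac{\log(r_k/\lceil D_k/2\rceil)}{\log r_k}<1.\]
Then infinitely many integers have all their base-$r_k$ digits less than $D_k$ for every $k$.
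\end{Main}

For a prime $r_k=p$ and $D_k=(p+1)/2$, the summand is less than $0.336$ when $p\in\{53,59\}$ and less than $0.327$ when $p\geq61$. This gives the threshold $50$ above.

Our results do not reach Graham's triple $3,5,7$, and they concern a smaller class of sets than the theorems in \cite{GMR}. The implied constants are ineffective.

\subsection{Overview of the paper}

Common elements are counted by a Fourier integral over a hyperplane of frequencies. Frequencies with many non-zero digits are controlled by Shmerkin's theorem (Section~\ref{s2}). The difficulty lies in those with few, since a single such frequency could cancel the main term. In Section~\ref{s3} we use the Subspace Theorem to limit the places where families of sparse frequencies can branch. In Section~\ref{s4} we show that the remaining branching carries almost no entropy. The main theorems are deduced in Section~\ref{s5}, and Section~\ref{s6} lists open questions.

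\section{Frequencies and their digits}\label{s2}

From now on, $\log$ is the base-$2$ logarithm, the bases are multiplicatively independent, and $p_1,\dots,p_d$ are probability vectors with $\sum_k\kappa(p_k)<1$. We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to $\Z$. Let
\[\Pi=\{\psi\in\R^d\mid\textstyle\sum_k\alpha_k\psi_k=0\},\]
where $\alpha$ lies in a fixed compact subset of $(0,\infty)^d$. Implied constants, and the positive constants $c$ and $C$, may depend on the bases, the $p_k$, and this compact set, but not on $\alpha$.

\subsection{Digits}

For real $t$, let $q_k(t)$ be the largest element of $r_k^\Z$ not exceeding $2^t$, and put $y_k(t)=2^t/q_k(t)\in[1,r_k)$. Integers $t$ are called \emph{positions}. The \emph{order} of $\theta\in\R^d\setminus\{0\}$ is the position $t$ with $2^{-t-1}<|\theta|\leq2^{-t}$.

Let $\theta_k^{(t)}$ be the multiple of $1/q_k(t)$ nearest to $\theta_k$, with ties broken downward. The vector
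\[\mathbf c_t(\theta)=\big(q_k(t+1)(\theta_k^{(t+1)}-\theta_k^{(t)})\big)_k\in\Z^d\]
takes $O(1)$ values. We say that $\theta$ \emph{has a digit at $t$} if $\mathbf c_t(\theta)\neq0$. For an interval of positions $J=[t,t')$, define
\[W_t(\theta)=\max_k\|q_k(t)\theta_k\|,\quad W(\theta;J)=\sum_{s\in J}W_s(\theta),\quad F_J(\theta)=\prod_k\prod_{q_k(t)\leq r_k^i<q_k(t')}|\varphi_k(r_k^i\theta_k)|.\]
The function $W_t$ is subadditive, and $F_J\leq1$ is multiplicative over adjacent intervals. We record four elementary facts.
\begin{enumerate}
\item[(D1)] If $\theta$ has a digit at $t$, then $W_t(\theta)\geq c_0:=1/(2\max r_k)$. If it has no digit in $[t,t')$, then $W_t(\theta)\ll2^{t-t'}$. So if $\theta$ has $s$ digits in $J$, then $1+W(\theta;J)\asymp1+s$.
\item[(D2)] By (D1), there is $g=g(m)$ such that a sum of $2m$ vectors $\pm\theta^i$ can have a digit at $t$ only if some $\theta^i$ has a digit in $[t,t+g)$.
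\item[(D3)] If $|\theta|\leq2^{-t}$, call $(q_k(t)\theta_k^{(t+L)})_k$ the \emph{pattern} of $\theta$ on $[t,t+L)$. It is within $O(2^{-L})$ of $(q_k(t)\theta_k)_k$. For $1\leq s\leq L$, vectors with at most $s$ digits in $[t,t+L)$ produce at most $(2L/s)^{Cs}$ patterns, even as $t$ varies.
\item[(D4)] Since $0\in\DC_k$ and $\gcd\DC_k=1$, we have $|\varphi_k|<1$ off $\Z$. Hence $F_J(\theta)\ll2^{-cW(\theta;J)}$.
\end{enumerate}

\subsection{A subexponential bound}

A \emph{$t$-cube} is a dyadic cube of side $2^{-t}$. For $J=[t,t')$ and $\beta>0$, put
\[S_\beta(J)=\sup_{\Omega,\Pi'}\ \sum_{\Omega'}\ \sup_{\Omega'}F_J^\beta.\]
Here $\Omega$ is a $t$-cube, $\Pi'$ is a translate of $\Pi$, and $\Omega'$ runs over the $t'$-cubes in $\Omega$ that meet $\Pi'$.

We use the following consequence of Shmerkin's formula for the $L^q$-dimensions of convolutions \cite[Theorems 7.2 and 7.5, Lemma 1.7]{Sh}. See \cite{CS} for general projections of product measures.

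\begin{theorem}[Shmerkin]\label{shm}
Let $R_1,\dots,R_d\geq2$ be pairwise multiplicatively independent integers. Let $x_1,\dots,x_d\in[0,1]$ be independent random variables, where the base-$R_k$ digits of $x_k$ are i.i.d.\ and take each value with probability at most $R_k^{-s_k}$. If $s=\sum s_k\leq1$, then
\[\PP\big(|\textstyle\sum_k\lambda_kx_k-z|\leq\varrho\big)\ll_\eps\varrho^{s-\eps},\]
uniformly in $z\in\R$, $0<\varrho\leq1$, and $\lambda$ in a compact subset of $(0,\infty)^d$.
\end{theorem}

\begin{lemma}\label{local}
There is $0<\beta_0<1$ such that $S_{\beta_0}(J)\ll_\eps2^{\eps|J|}$ for every $\eps>0$ and every $J$.
\end{lemma}

\begin{proof}
Let $R_k=r_k^{m_k}$ and $f_k(x)=\prod_{0\leq i<m_k}\varphi_k(r_k^ix)$. For $0\leq j<R_k$, let $\omega_k(j)$ be the maximum of $|f_k|$ on $[j/R_k,(j+1)/R_k]$. Bernstein's inequality gives
\[\sum_j\omega_k(j)\leq R_k\int_0^1|f_k|+\int_0^1|f_k'|\leq8R_k\int_0^1|f_k|.\]
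We may therefore choose the $m_k$, and then $\beta_0<1$, so that $\sum_j\omega_k(j)^{\beta_0}=R_k^{s_k}$ with $s=\sum s_k<1$. Let $\nu$ be the law of $(x_k)$ in Theorem~\ref{shm} with digit probabilities $\omega_k(j)^{\beta_0}R_k^{-s_k}$, extended periodically to $\R^d$.

In the coordinates $x_k=q_k(t)\theta_k$, the supremum of $F_J^{\beta_0}$ on $\Omega'$ is $\ll2^{s|J|}$ times the $\nu$-measure of the $C2^{-|J|}$-neighborhood of $\Omega'$. These neighborhoods have bounded overlap and lie in a bounded part of a slab of width $O(2^{-|J|})$ around $\Pi'$. By Theorem~\ref{shm}, that set has measure $\ll_\eps2^{-(s-\eps)|J|}$.
\end{proof}

\subsection{The relative position of the scales}

We need the following case of Baker's theorem \cite{BW}. Let $k\neq l$, let $x$ be a positive rational of height at most $2^\ell$ with $\ell\geq1$, and let $|i|,|j|\leq B$ be integers with $B\geq2$. Then
\begin{equation}\label{baker}
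r_k^ir_l^jx=1\qquad\text{or}\qquad|r_k^ir_l^jx-1|\geq B^{-C\ell}.
\end{equation}

Let $\TT\subseteq(\R/\Z)^d$ be the closure of $\{(t/\log r_k)_k\mid t\in\R\}$, with its Haar probability measure. We identify $x\in\TT$ with $y=(r_k^{\{x_k\}})_k$. Then $y(t)$ equidistributes in $\TT$, uniformly over long real intervals. The next two lemmas say that $y$ is rarely near a hyperplane. Estimates in this spirit appear in \cite{CMS,BC}.

\begin{lemma}\label{effective}
For $b\in\R^d\setminus\{0\}$, an interval of length $R\geq2$ contains $\ll R^{1-2^{-d}}$ integers $t$ with $|\sum_kb_ky_k(t)|\leq R^{-C}|b|$.
\end{lemma}

\begin{proof}
We induct on the number $j$ of non-zero coefficients, with a constant $C_j$ and the bound $R^{1-2^{-j}}$. For $j=1$ there are no solutions. Suppose $j>1$ and there are $\delta R$ solutions, with $\delta R$ large. By the pigeonhole principle, there are integers $1\leq s,i_1,\dots,i_d\ll R$ such that, for $\gg\delta^2R$ solutions $t$, the position $t+s$ is also a solution and $y_k(t+s)=z_ky_k(t)$ for all $k$, where $z_k=2^sr_k^{-i_k}\asymp1$.

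Choose $k\neq l$ with $|b_k|=|b|$ and $b_l\neq0$. These $t$ satisfy $|\sum_ib_i(z_i-z_l)y_i(t)|\ll R^{-C_j}|b|$, and $|z_k-z_l|\gg R^{-C}$ by \eqref{baker}. If $C_j$ is large enough, the inductive hypothesis gives $\delta^2\ll R^{-2^{1-j}}$.
\end{proof}

\begin{lemma}\label{ball}
For $b\in\R^d$, $1\leq k\leq d$, and $\delta>0$, the set of $y\in\TT$ with $|\sum_ib_iy_i|<\delta|b_k|y_k$ has measure $O(\delta^{1/d})$. The implied constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the tangent space of $\TT$ in the coordinates $\ln y_i$. It contains $(1,\dots,1)$. It also contains a vector $a=(v_i\ln r_i)_i$ with all $v_i$ rational and non-zero, and the coordinates of such a vector are distinct.

Assume $\delta\leq1$ and $b_k\neq0$. We prove the bound $O(\delta^{1/j})$ when $b$ has $j$ non-zero entries; the case $j=1$ is trivial. Choose $l$ in the support of $b$ to maximize $|a_l-a_k|$. Subtracting a constant vector and rescaling, we may assume that $a_l=0$, $a_k=1$, and $|a_i|\leq2$ on the support of $b$.

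Along the flow in direction $a$, the function $f=\sum b_iy_i$ has derivative $f'=\sum a_ib_iy_i$, which has fewer terms. By induction, $|f'|<\delta^{1-1/j}|b_k|y_k$ only on a set of measure $O(\delta^{1/j})$. A unit time interval splits into $O(1)$ pieces on which no relevant $y_i$ jumps and $f'$ has constant sign, because a real exponential sum with at most $d$ terms has fewer than $d$ zeros. On each piece, the times at which $|f|<\delta|b_k|y_k$ and $|f'|\geq\delta^{1-1/j}|b_k|y_k$ have measure $O(\delta^{1/j})$. The flow preserves Haar measure, so the bound follows.
\end{proof}

\section{The branching of sparse frequencies}\label{s3}

\subsection{Sums of few terms}

We use the interval form of the Subspace Theorem \cite[Theorem 1.2 and (1.7)]{EF}.

\begin{theorem}[Evertse and Ferretti]\label{EF}
Let $\mathcal S\ni\infty$ be a finite set of places of $\Q$, let $l\geq2$, and let $0<\delta\leq1$. For $v\in\mathcal S$, let $\mathsf L_{1v},\dots,\mathsf L_{lv}$ be linearly independent forms among $x_1,\dots,x_l,x_1+\cdots+x_l$. Let $c_{iv}$ be reals with $\sum_ic_{iv}=0$ and $\sum_v\max_ic_{iv}\leq1$. Consider the $X\geq l^{1/\delta}$ for which some $x\in\Q^l$ with no vanishing non-empty subsum satisfies
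\[\prod_{v\in\mathcal S}\max_i\big(|\mathsf L_{iv}(x)|_vX^{-c_{iv}}\big)\prod_{v\notin\mathcal S}\max_i|x_i|_v\leq X^{-\delta}.\]
These $X$ lie in $O_l(\delta^{-2}\log(2/\delta))$ intervals $[X_h,X_h^\omega)$, where $\omega=\delta^{-1}\ln6l$.
\end{theorem}

Fix an integer $K\geq1$. Put $M=d!(K+2)^d$, and let $Q$ be the least power of two exceeding $CM$, for a sufficiently large $C$. Let $L=Q^j$ with $j\geq1$. Given positions $t_1,\dots,t_d$, a \emph{term} is an expression $a/(q_1\cdots q_d)$, where $a$ is an integer with $0<|a|\leq2^{2dL/Q}$ and each $q_k\in r_k^\Z$ satisfies $|\log q_k-t_i|\leq2L$ for some $i$.

We call $(j,e)$ \emph{regular} if the following holds whenever $\{t_1,\dots,t_d\}$ has diameter at most $Q^eL$. Every list of at most $M$ terms, with sum $\Sigma$, splits into vanishing subsums and a remainder such that:
\begin{enumerate}
\item[(a)] within each vanishing subsum, and for each $k$, the values of $q_k$ differ by a factor of at most $2^{L/2}$;
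\item[(b)] each term of the remainder has absolute value at most $2^{L/(4d)}|\Sigma|$.
\end{enumerate}
For fixed $e$ and large $j$, this follows from the classical lower bound for sums of $S$-units \cite{Ev}. We need to count the exceptions with an exponent that does not depend on $K$.

\begin{lemma}\label{regular}
For each integer $e\geq1$, the number of $j$ for which $(j,e)$ is not regular is $\ll_KQ^{(d+2)e}$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ consist of $\infty$ and the primes dividing $r_1\cdots r_d$, and put $\zeta=(2d+2)M/Q$. We claim that, apart from $\ll_KQ^{(d+2)e}$ values of $j$, any $l\leq M$ terms with no vanishing subsum satisfy
\begin{equation}\label{sunit}
|x_1+\cdots+x_l|_v\geq2^{-\zeta L}\max_i|x_i|_v\qquad(v\in\mathcal S).
\end{equation}
Suppose this fails at $v_0$, with the maximum attained at $i=1$. Multiply all terms by $\prod_kq_k(t_1)$. Use the coordinate forms, except that $\mathsf L_{1v_0}=x_1+\cdots+x_l$. Let $z_{iv}$ be $\log|x_i|_v$ rounded up to a multiple of $L/(Q|\mathcal S|)$, and then decrease $z_{1v_0}$ by $\zeta L$. We have $|\mathsf L_{iv}(x)|_v\leq2^{z_{iv}}$ and $|z_{iv}|\ll Q^eL$. By the product formula, $\sum_{i,v}z_{iv}\leq-lL/Q$.

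Theorem~\ref{EF} therefore applies with
\[\log X=CQ^eL,\qquad c_{iv}=\frac{z_{iv}-l^{-1}\sum_hz_{hv}}{\log X},\qquad\delta=\frac1{CQ^{e+1}}.\]
Once the integers $\lfloor(t_i-t_1)/L\rfloor$ are fixed, the array $(z_{iv}/L)$ has $O_K(1)$ possible values, independently of $j$. So only $\ll_KQ^{(d-1)e}$ arrays $(c_{iv})$ occur. Each gives $\ll_KeQ^{2e}$ intervals, and each interval accounts for $\ll_Ke$ values of $j$. The condition $X\geq l^{1/\delta}$ excludes $O_K(1)$ further values. This proves the claim.

Now remove minimal vanishing subsums from a list until none is left. Then \eqref{sunit} at $\infty$ gives (b). In a minimal vanishing subsum, apply \eqref{sunit} to all terms but one. This shows that any two of its terms have $v$-adic sizes within a factor $2^{\zeta L}$, for all $v\in\mathcal S$. By multiplicative independence, their values of $\log q_k$ differ by $O(\zeta L)$. This gives (a), by the choice of $Q$.
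\end{proof}

\subsection{Thin frequencies}

A vector $\psi$ of order $t$ is \emph{thin at depth $L=Q^j$} if its digits in $[t,t+L)$ can be covered by $K$ intervals of length $L/Q$. In that case, for each $k$,
\begin{equation}\label{rep}
\psi_k=\sum_{i=0}^K\frac{a_i}{q_k(s_i)}+O(2^{-t-L}),\qquad s_i\in[t,t+L],\quad a_i\in\Z,\quad|a_i|\ll2^{L/Q}.
\end{equation}
In the next two lemmas, all depths are assumed to be large in terms of $K$.

\begin{lemma}\label{det}
There do not exist $\psi^1,\dots,\psi^d\in\Pi$, of orders $t_1,\dots,t_d$, and depths $L_2\leq\cdots\leq L_d$, with $L_a=Q^{j_a}$, such that for each $2\leq a\leq d$:
\begin{itemize}
\item $\psi^1,\dots,\psi^a$ are thin at depth $L_a$, and $|t_a-t_i|\geq2L_a$ for all $i<a$;
\item $\{t_1,\dots,t_a\}$ has diameter at most $Q^eL_a$ for some $e$ with $(j_a,e)$ regular.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta_a$ be the largest absolute value of an $a\times a$ minor of the matrix with rows $2^{t_i}\psi^i$, $i\leq a$. Then $\Delta_1>1/2$ and $\Delta_d=0$. We reach a contradiction by showing inductively that $\Delta_a\geq2^{-aL_a/(2d)}$ for $a\geq2$. Write $L=L_a$.

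Choose $k$ with $2^{t_a}|\psi_k^a|>1/2$. Column $k$ is a bounded linear combination of the other columns. Hence the first $a-1$ rows have a minor of size $\gg\Delta_{a-1}$ that avoids column $k$. Adjoin row $a$ and column $k$, substitute \eqref{rep}, and expand. Up to an error $O(2^{-L})$ and a common factor, the resulting minor is a sum of at most $M$ terms.

Call a term \emph{special} if it takes column $k$ from row $a$. The special terms have sum $\gg\Delta_{a-1}$ in absolute value. Since $|t_a-t_i|\geq2L$, property (a) prevents special and non-special terms from sharing a vanishing subsum. So the remainder contains a term of size $\gg_K\Delta_{a-1}$. By (b), $\Delta_a\gg_K2^{-L/(4d)}\Delta_{a-1}$, which completes the induction.
\end{proof}

\begin{lemma}\label{origin}
Suppose the bases are pairwise coprime, $(j,e)$ is regular, and $L=Q^j$. Let $\psi$ have order $t$ with $|t|\leq Q^eL$. If either $t\geq1$ and $\sum\psi_k\in\Z$, or $t\leq-2L$ and $\sum\psi_k=0$, then $\psi$ is not thin at depth $L$.
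\end{lemma}

\begin{proof}
Suppose $\psi$ is thin. The non-zero summands in \eqref{rep}, together with the integer $-\sum\psi_k$ if it is non-zero, are terms for the positions $t$ and $0$. Their sum is $O(2^{-t-L})$, so all terms of the remainder are $O(2^{-t-L/2})$. Let $x_k\in\Z[1/r_k]$ be the sum of the other terms that come from $\psi_k$.

In the first case $\sum x_k\in\Z$, so every $x_k$ is an integer by coprimality. In the second case, (a) shows that no vanishing subsum involves two bases, so every $x_k$ is zero. In either case $|\psi|\ll_K2^{-t-L/2}$, a contradiction.
\end{proof}

\subsection{Levels and classes}

Let $e(j)$ be the largest $e\leq\sqrt j$ with $(j,e)$ regular, or $0$ if there is none. Put $f(j)=\min_i(e(i)+|i-j|)$. By Lemma~\ref{regular}, $\sum_jQ^{-(d+3)f(j)}<\infty$. Starting from a large $j_{-1}$, define for $b\geq0$
\[e_b=\lfloor f(j_{b-1})/10\rfloor,\qquad j_b=j_{b-1}+e_b,\qquad\ell_b=Q^{j_b}.\]
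We call this a \emph{system of levels}. Since $f$ is $1$-Lipschitz and $f\leq e$, we have:
\begin{enumerate}
\item[(L1)] $e_b\to\infty$, $e_b\leq\sqrt{j_b}$, and $e_{b+1}\leq2e_b$;
\item[(L2)] $(j,j_{b+2}-j)$ is regular whenever $j_{b-1}<j\leq j_b$;
\item[(L3)] $\sum_bQ^{-12(d+3)e_b}$ can be made as small as we wish by increasing $j_{-1}$.
\end{enumerate}
A \emph{$b$-block} is a dyadic interval of length $\ell_b$. A vector is \emph{$b$-thin} if it fails to be thin at depth $Q^j$ for fewer than $e_b/d$ of the $j\in(j_{b-1},j_b]$. Any $d$ such vectors are thin at a common depth in this range.

\begin{lemma}\label{comb}
Let $b_1\leq b_2$. Let $T$ be a set of orders of vectors in $\Pi$ that are $b$-thin for all $b\in[b_1,b_2]$. If $T$ has diameter at most $\ell_{b_2+2}$, then $T$ meets $O(1)$ of the $b_1$-blocks, with a constant depending only on $d$.
\end{lemma}

\begin{proof}
Otherwise $T$ has a $6\ell_{b_1}$-separated subset $T_d$ of size $3^d$. Given $T_a$, of diameter $D_a$, cut its convex hull into thirds. Let $T_{a-1}$ be the part in the most populous third, and choose $t_a\in T_a$ at distance at least $D_a/3$ from that third. Finally choose $t_1\in T_1$.

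For $a\geq2$, let $b(a)\leq b_2$ be maximal with $6\ell_{b(a)}\leq D_a$. Then $b(a)$ is non-decreasing and $D_a\leq\ell_{b(a)+2}$. For each level, fix a depth at which all $d$ chosen vectors are thin, and let $L_a$ be the depth for $b(a)$. By (L2), this contradicts Lemma~\ref{det}.
\end{proof}

A vector of order $t$ is \emph{$b$-light} if it has fewer than $Ke_b/d$ digits in $[t,t+\ell_b)$. It is then $b$-thin, because a failure at depth $Q^j$ requires $K$ digits in $[t+Q^{j-1},t+Q^j)$. For $J=[a,n)$, call the level $b$ \emph{bad} if some $b$-light vector in $\Pi$ has order $t>a$ with
\begin{equation}\label{obstacle}
n\in[t+2\ell_b,\,t+3\ell_{b+1}].
\end{equation}
Let $B(J)$ be the number of bad levels. By (L1), $B(J)=o(\log|J|)$ as $|J|\to\infty$, uniformly in $\alpha$.

\begin{proposition}\label{classes}
For all $\eps>0$ and $m\geq1$, there are a system of levels, a power of two $h(\eps,m)$, and a constant $C(\eps,m)$ with the following property. Let $w\geq C(\eps,m)(1+B(J))$, and let $\mathcal F$ be a subset of a translate of $\Pi$ on which $W(\,\cdot\,;J)\leq w$. Then $\mathcal F$ splits into at most $2^{\eps w}$ classes. For each class there are at most $\eps w$ dyadic intervals of length $h(\eps,m)$, called \emph{leaves}, which contain every order in $J$ of a sum of $m$ differences of elements of the class.
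\end{proposition}

\begin{proof}
Let $K'$ be large and $K=5dmg(m)K'$, and take $h(\eps,m)=\ell_0$. Only digits in $J=[a,n)$ are counted. Fix $\theta\in\mathcal F$.

\emph{Rich blocks.} A $Q$-adic interval of length $Q^j$ is \emph{crowded} if it and its right neighbor together have more than $K'$ children containing digits of $\theta$. Let $n_j$ be the number of $Q$-adic intervals of length $Q^j$ that contain digits. There are $\ll(n_{j-1}-n_j)/K'$ crowded intervals of length $Q^j$, hence $\ll w/K'$ in all. A $b$-block is \emph{rich} if it contains at least $e_b/(2md)$ crowded intervals with $j_{b-1}<j\leq j_b$.

\emph{Open regions.} The \emph{$b$-th region} is the union of the $b$-blocks lying below $n-2\ell_b$ whose parent blocks do not lie below $n-2\ell_{b+1}$. It is contained in $[n-3\ell_{b+1},n-2\ell_b]$. The regions cover all but the last $3\ell_0$ positions of $J$. Call the $b$-th region \emph{open} if $b$ is bad or if $\theta$ has at least $K'e_b$ digits in $[n-3\ell_{b+1},n-\ell_b)$. The sum of $e_b$ over all rich blocks and all open regions of non-bad level is at most some $E\ll mw/K'$.

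\emph{Marked blocks.} We mark blocks inside the open regions, from the largest down. Given a $b$-block $I$, let $I^*$ be the smallest marked block strictly containing it, or its region if there is none. Let $b^*$ be the level of the maximal blocks into which $I^*$ is divided. We call $I$ a \emph{candidate} if it contains the order of a vector in $\Pi$ that is $b'$-thin for all $b<b'\leq b^*$. We mark $I$ if it is a rich candidate. The class of $\theta$ is given by its open regions and marked blocks.

These data form a forest. By Lemma~\ref{comb} and (L1), a node has $\ll Q^{2e_b}$ possible children of level $b$, and this list does not depend on $\theta$. Attach the open regions of non-bad level to one extra root. Give each of them, and each marked block, the weight $x^{e_b}$, where $x=Q^{-12(d+3)-2}$. By (L3), the possible children of any node have total weight at most $1/4$. By induction on the height, the sum over all finite trees below a node of the product of their weights is at most $e^{2/4}\leq2$. So there are at most $2^{1+B(J)}x^{-E}$ classes. Since $\log Q\ll_m\log K'$, this is at most $2^{\eps w}$ when $K'$ and $C(\eps,m)$ are large.

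\emph{Leaves.} For each node $I^*$, take the $0$-blocks in $I^*$ containing the order of a vector in $\Pi$ that is $b$-thin for all $0\leq b\leq b^*$; a marked $0$-block is its own leaf. Add the $O(1)$ blocks at the ends of $J$. By Lemma~\ref{comb}, there are $\ll E+B(J)+1$ leaves, which is at most $\eps w$.

Let $\psi$ be a sum of $m$ differences within a class, with order $t>a$ in the $b$-th region. If that region were not open, (D2) would make $\psi$ $b$-light, and $b$ would be bad. So the region is open. Let $I^*$ be the smallest node containing $t$. Suppose that $b'\leq b^*$ and that $\psi$ is $b''$-thin for all $b'<b''\leq b^*$. The $b'$-block containing $t$ is then an unmarked candidate, so it is rich for no element of the class. By (D2), $\psi$ is thin at depth $Q^j$ unless the $Q$-adic interval of that length containing $t$ is crowded for one of its $2m$ summands. Thus $\psi$ is $b'$-thin. By descending induction, $t$ lies in a leaf.
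\end{proof}

\section{A bound for the Fourier integral}\label{s4}

This section replaces the subexponential bound of Lemma~\ref{local} by one that depends only on the number of bad levels.

\begin{theorem}\label{main}
There are $\beta<1$ and finitely many systems of levels such that $S_\beta(J)\ll2^{CB(J)}$ for all $J$, where $B(J)$ now counts the bad levels of all these systems.
\end{theorem}

\subsection{Separation of sparse frequencies}

Baker's theorem does not apply directly to a relation among three or more bases. We pass to ratios of minors, which involve only two.

Let $T$ be a finite set of positions, and let $\psi_t\in\Pi$ have order $t$ for each $t\in T$. For a power of two $u$, the \emph{rank of $t$ at scale $u$} is the largest $\rho$ with the following property: the dyadic interval of length $u$ around $t$ contains $t_1,\dots,t_\rho\in T$ such that the matrix with rows $2^{t_i}\psi_{t_i}$ has a $\rho\times\rho$ minor of absolute value at least $2^{-u}$. The rank lies in $[1,d-1]$ and is non-decreasing in $u$. Call $t$ \emph{$(u,v)$-stable} if its ranks at scales $u$ and $v$ agree.

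\begin{lemma}\label{sep}
Let $u\geq C$ and $v\geq8u$ be powers of two. To each dyadic interval $[\tau,\tau+u)$ containing a $(u,v)$-stable point, one can assign one of $O(1)$ colors and a list of fewer than $d$ vectors $\psi_t$, $t\in[\tau,\tau+u)$, as follows. Let $\tau\neq\tau'$ have the same color and lie in one dyadic interval of length $v$, and let $8u\leq L\leq v$.
\begin{enumerate}
\item[(a)] If the two lists have the same patterns on $[\tau,\tau+L)$ and $[\tau',\tau'+L)$, then $|\tau-\tau'|\geq2^{cL}$.
\item[(b)] If $\ell\geq1$ and the lists have no digits in $[\tau+\ell,\tau+L)$ and $[\tau'+\ell,\tau'+L)$, respectively, then $|\tau-\tau'|\leq C\ell$ or $|\tau-\tau'|\geq2^{cL/\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a list realizing the rank, with matrix $U$. Let $\mathcal J$ be the set of columns of its largest $\rho\times\rho$ minor. Since the rows lie in $\Pi$, there is a set $\mathcal J'=(\mathcal J\setminus\{k\})\cup\{l\}$, with $k\in\mathcal J$ and $l\notin\mathcal J$, for which $\xi(\tau):=|\det U_{\mathcal J'}/\det U_{\mathcal J}|\asymp1$. The color is $(\mathcal J,\mathcal J')$.

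Let $U'$ be the matrix for $\tau'$, and choose $A$ so that $U'$ and $AU$ agree in the columns $\mathcal J$. By stability and Cramer's rule, $U'=AU+O(2^{u-v})$. Hence $\xi(\tau')=\xi(\tau)+O(2^{2u-v})$. On the other hand, (D3) gives
\[\xi(\tau)=\frac{q_k(\tau)}{q_l(\tau)}\,x(\tau)\big(1+O(2^{2u-L})\big),\]
where $x(\tau)$ is the corresponding ratio of minors of the matrix of patterns. Thus
\[|r_k^ir_l^jx(\tau)/x(\tau')-1|\leq2^{-L/2}\]
for some integers with $|i|\asymp|j|\asymp|\tau-\tau'|$. In case (a), $x(\tau)=x(\tau')$. In case (b), their ratio has height $2^{O(\ell)}$, so the left-hand side can vanish only if $|\tau-\tau'|\ll\ell$. Both conclusions now follow from \eqref{baker}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $J=[a,n)$. Choose a point $\theta\in\Pi'$ in each $n$-cube that occurs in the definition of $S_\beta(J)$, and let $F^*(\theta)$ be the supremum of $F_J$ on that cube. We will show that, for each small $\eps>0$, there are finitely many systems of levels such that
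\begin{equation}\label{goal}
\sum_{W(\theta;J)\leq w}F^*(\theta)^{\beta_0}\leq2^{C\eps w}\qquad\text{whenever }w\geq C(\eps)(1+B(J)).
\end{equation}
In this proof, unadorned constants are independent of $\eps$. By (D4), $F^*(\theta)\ll2^{-cW(\theta;J)}$. Taking $\beta=(1+\beta_0)/2$ and $\eps$ small, and summing over $w$, gives the theorem.

\medskip\noindent\emph{Parameters.} Put $h=h(\eps,1)$, $\eta=\eps/h$, and $P=\lceil d/\eta\rceil$. Let $m_1=1$, and for $i\leq P$ put
\[h_i=\max(h,h(\eps2^{-i},m_i)),\qquad m_{i+1}=m_i+\lceil h_i/\eta^2\rceil.\]
Let $\sigma>0$ be small in terms of $h$ and $P$. Let $v_0$ be a power of two that is large in terms of everything so far. For $0\leq i<P^2$, put
\[v_{i+1}=\max\big(2^{2^{v_i}},\,h(\eta2^{-2^{v_i}},1)\big),\]
and write $v_*=v_{P^2}$. Apply Proposition~\ref{classes} with each pair of arguments of $h(\cdot,\cdot)$ above, enlarging leaves to length $h_i$ or $v_{i+1}$ where needed. The common refinement has at most $2^{3\eps w}$ classes, so it suffices to bound the sum over one class.

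Let $\theta$ be a random element of the class, with probabilities proportional to $F^*(\theta)^{\beta_0}$. The logarithm of the sum is $H(\theta)+\beta_0\EE\log F^*(\theta)$, where $H$ is Shannon entropy. Put $\mu(t)=\EE W_t(\theta)$ for $t\in J$. We regard $\mu$ as a measure on $\Z$, of mass at most $w$.

Let $[\theta]_t$ be the $t$-cube containing $\theta$. For $I=[t,t')$, put $H_I=H([\theta]_{t'}\mid[\theta]_t)$. This is additive over adjacent intervals, and $H(\theta)=H_J$. Let $\pi_I$ be the probability that two copies of $\theta$, independent given $[\theta]_t$, differ by a vector with order in $I$. When they do not, their $t'$-cubes are equal or adjacent. Hence
\begin{equation}\label{HI}
H_I\leq d|I|\qquad\text{and}\qquad H_I\ll1+\pi_I|I|.
\end{equation}
Let $J^\circ$ be the union of the dyadic intervals of length $v_*$ in $J$ at distance at least $v_*$ from its ends. The rest of $J$ contributes $O(v_*)\leq\eps w$ to $H_J$.

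\medskip\noindent\emph{Step 1: sets of small mass carry little information.} We claim that for every $\mathcal M\subseteq J^\circ$, the variable $\mathbf c_{\mathcal M}=(\mathbf c_t(\theta))_{t\in\mathcal M}$ satisfies
\begin{equation}\label{reveal}
H(\mathbf c_{\mathcal M})\leq C\eps w+C_1\mu(\mathcal M),
\end{equation}
where $C_1$ depends on $m_P$ but not on $v_0$.

Choose $i\leq P$ so that the positions with $1/(\eta m_{i+1})\leq\mu(t)<1/(\eta m_i)$ have total mass at most $\eta w$. Put $m=m_i$. Let $\mathcal L$ be the union of the leaves for $(\eps2^{-i},m)$, so that $|\mathcal L|\leq h_iw$. Let $Y$ be the sum of $m$ independent copies of $\theta$. Splitting according to whether $\mu(t)$ lies above, in, or below the chosen range gives
\[\sum_{t\in\mathcal L\cap J}\EE W_t(Y)\leq\sum_{t\in\mathcal L}\min(1,m\mu(t))\leq3\eta mw.\]

Apply Proposition~\ref{classes} to the values of $Y$, with parameters $(\eps,1)$ and weight $mw$. Conditioning on the class of $Y$ costs entropy at most $\eps mw$. Any order in $J$ of a difference of two values of $Y$ now lies both in $\mathcal L$ and in one of the new leaves. So $J$ splits into $\ll\eps mw$ intervals, each of which either contains no such order or is a new leaf inside $\mathcal L$. By \eqref{HI}, an interval of the first kind contributes $O(1)$ to the entropy of $[Y]_n$. One of the second kind contributes $O(1)$ plus $dh$ times the probability that $Y$ has a digit in it. Therefore
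\[H([Y]_n)\ll\eps mw+h\eta mw\ll\eps mw.\]

For $t\in J^\circ$, let $\mathcal A_t$ be the event that $W_t\geq c_0/2$ at the lowest corner of $[Y]_n$. Let $\mathcal B_t$ be the event that one of the $m$ copies has a digit at $t$. Both have probability $\ll m\mu(t)$. On $\mathcal B_t\setminus\mathcal A_t$, one copy has $W_t\geq c_0$ and another has $W_t\geq c_0/(4m)$. This event has probability $\ll m^3\mu(t)^2$, so its indicator has entropy $\ll_m\mu(t)$. Given $[Y]_n$, the values of $\mathbf c_t$ on all $m$ copies therefore have entropy $\ll_m\mu(t)$. Thus $mH(\mathbf c_{\mathcal M})\leq H([Y]_n)+O_m(\mu(\mathcal M))$, which proves \eqref{reveal}.

\medskip\noindent\emph{Step 2: dense intervals.} Call a dyadic interval $I$ \emph{dense} if $|I|\geq v_0$ and $\mu(3I)>\sigma|I|$, where $3I$ is the concentric triple of $I$. By the Vitali covering lemma, the dense intervals cover $\ll w/\sigma$ positions. Cut their union inside $J^\circ$ into dyadic intervals $I=[t,t')$ of length $v_0$. By Jensen's inequality and Lemma~\ref{local}, each satisfies
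\[H_I+\beta_0\,\EE\log\sup_{[\theta]_{t'}}F_I\leq\log S_{\beta_0}(I)\leq\eps\sigma v_0.\]
Their total contribution to $H_J$ is thus at most $-\beta_0\EE\log F^*(\theta)+C\eps w$.

The rest of $J^\circ$ consists of at most $\eps w$ leaves of length $h$ and $\ll\eps w$ intervals with $\pi_I=0$. Call one of these leaves \emph{active} if $\pi_I\geq1/h$. By \eqref{HI}, it remains to prove that
\begin{equation}\label{active}
\sum_{I\text{ active}}H_I\ll\eps w.
\end{equation}

By Markov's inequality, each active leaf contains the order $t$ of a difference $\psi_t$ with the following two properties. For every dyadic $I\ni t$ of length $2^j\in[2,v_*]$, it has $\ll hj^2\mu(3I)$ digits in $3I$. If $|I|=8v_{iP}$ with $0\leq i<P$, it has $\ll hP\mu(3I)\leq hP\sigma|I|$ digits there. Let $T$ be the set of these orders, one for each active leaf. Let $\nu$ be $\mu$ plus counting measure on $T$; it has mass at most $2w$.

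\medskip\noindent\emph{Step 3: the active leaves are very sparse.} Ranks are monotone, so there is a pair $(u,v)=(v_{iP},v_{(i+1)P})$ for which all but $\eta w$ points of $T$ are stable. Delete the unstable points. Then, as long as possible, choose a dyadic interval $I$ of length $2^j\geq2$ containing $k\geq1$ remaining points with $\nu(3I)>\eta^{-1}j^2k$, and delete those points. Each interval is used at most once, so $\ll\eta w$ points are deleted in all.

Let $T_1$ be what remains, and let $k(L)$ be the largest number of its points in a dyadic interval of length $L$. Every dyadic $I$ meeting $T_1$ with $|I|\geq2$ satisfies
\begin{equation}\label{prune}
\nu(3I)\leq\eta^{-1}(\log|I|)^2k(|I|).
\end{equation}
Take the constant $c\leq1/8$ in Lemma~\ref{sep} to be a power of two. Let $L\geq8u$ be a power of two with $2^{cL}\leq v$. Suppose that, for each interval $[\tau,\tau+u)$ meeting $T_1$, the listed vectors have at most $s$ digits in $[\tau,\tau+L)$. Then Lemma~\ref{sep}(a) and (D3) give
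\begin{equation}\label{EK}
k(2^{cL})\ll u(2L/s)^{Cs}.
\end{equation}

Put $R_0=2^{8cu}$ and $R_{i+1}=2^{\lceil R_i^{1/4}\rceil}$. A \emph{stage} is an index $i$ with $2^{R_i}\leq v$. With $L=8u$ and $s=ChP\sigma L$, the bound \eqref{EK} gives $k(R_0)\leq R_0^{1/10}$, by the choice of $\sigma$. If $k(R_i)\leq R_i^{1/10}$ at a stage $i$, then \eqref{prune} lets us take $L=R_i$ and $s=Ch\eta^{-1}(\log R_i)^4R_i^{1/10}$. This gives $k(2^{cR_i})\leq2^{R_i^{1/9}}$, and in particular $k(R_{i+1})\leq R_{i+1}^{1/10}$. Write $\nu_t(x)=\nu([t-x,t+x])$. By induction and \eqref{prune}, at every stage,
\begin{equation}\label{thin}
1\leq\nu_t(x)\leq2^{R_i^{1/8}}\qquad(t\in T_1,\ 0\leq x\leq2^{cR_i}).
\end{equation}

\medskip\noindent\emph{Step 4: creating gaps.} At stage $i$, put $A_i=2^{\lceil R_i^{1/2}\rceil}$. There are $\gg R_i^{1/2}$ numbers $\ell=A_i^{2j}$ with $j\geq1$ and $2A_i\ell\leq2^{cR_i}$. The ranges $[\ell/4,2A_i\ell]$ are disjoint. By \eqref{thin}, the sum of $\log(\nu_t(2A_i\ell)/\nu_t(\ell/4))$ over these $\ell$ is at most $R_i^{1/8}$. So for one of them, call it $L_i$, we have
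\[\nu_t(2A_iL_i)\leq(1+R_i^{-1/8})\,\nu_t(L_i/4)\]
for all but a proportion $O(R_i^{-1/4})$ of the $t\in T_1$. Remove the exceptions at all stages to get $T_2$. Then $|T\setminus T_2|\ll\eta w$. Define
\[\mathcal M=\bigcup_i\bigcup_{t\in T_2}[t+L_i,\,t+A_iL_i).\]
To bound the mass from stage $i$, take a maximal subset of $T_2$ with gaps greater than $L_i/2$. The intervals of radius $L_i/4$ around its points are disjoint, and the annuli with radii $L_i/4$ and $2A_iL_i$ cover that part of $\mathcal M$. Hence $\mu(\mathcal M)\leq2w\sum_iR_i^{-1/8}$.

The set $\mathcal M$ stays at distance at least $v_*/2$ from $n$, and Step 1 used only that this distance is large. So \eqref{reveal} applies, and $H(\mathbf c_{\mathcal M})\ll\eps w$ since $v_0$ is large.

\medskip\noindent\emph{Step 5: the gaps prevent branching.} Consider the active leaves containing a point $t\in T_2$. For each, choose if possible a difference $\psi'$, with order in that leaf, of two elements of the class that have the same value of $\mathbf c_{\mathcal M}$. Let $T'$ be the set of these orders. Conditioning on $\mathbf c_{\mathcal M}$ and using the chain rule and \eqref{HI}, we get
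\[\sum_{I\text{ active}}H_I\ll H(\mathbf c_{\mathcal M})+|T|+h|T\setminus T_2|+h|T'|.\]
It therefore suffices to prove that $|T'|\ll\eta w$.

Define ranks using the vectors $\psi'$. There is a pair $(u',v')=(v_j,v_{j+1})$ with $u\leq u'<v'\leq v$ for which all but $\eta w$ points of $T'$ are stable. Let $i_0$ be the first index with $R_{i_0}\geq u'$, and let $i_1$ be the last with $2^{R_{i_1}}\leq v'$. Then $R_{i_0}\leq2^{u'}$, so $i_0\leq i_1$.

By (D1), $\psi'$ has no digit in $[t+L_i,t+A_iL_i-C)$. For $i_0\leq i\leq i_1$, we may therefore apply Lemma~\ref{sep}(b) with $\ell=2L_i$ and $L=A_iL_i/2$. It shows that two stable points of the same color, in one dyadic interval of length $v'$, are at distance at most $CL_i$ or at least $2^{cA_i/5}$. Now $2^{cA_i/5}>C2^{R_{i+1}}$. This exceeds $CL_{i+1}$ if $i<i_1$, and it exceeds $v'$ if $i=i_1$. By descending induction, the distance is at most $CL_{i_0}\ll2^{2^{u'}}$.

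So each dyadic interval of length $v'$ contains $\ll2^{2^{u'}}$ stable points. By the definition of $v'$, at most $\eta2^{-2^{u'}}w$ such intervals meet $T'$. Hence $|T'|\ll\eta w$. This proves \eqref{active}, \eqref{goal}, and the theorem.\qed

\section{Intersections of restricted digit Cantor sets}\label{s5}

For $n\geq1$, let $X_1,\dots,X_d$ be independent random integers, where $0\leq X_k<q_k(n)$ has independent base-$r_k$ digits with law $p_k$. Then $\prod_k|\EE e(\theta_kX_k)|=F_{[0,n)}(\theta)$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{A}]
Take the $p_k$ uniform and $n=\log N+O(1)$ with all $q_k(n)\geq N$. Majorize the indicator of $[-1,1]^{d-1}$ by a function whose Fourier transform is bounded and compactly supported. The probability that $(X_k)$ satisfies the stated inequalities is then
\[\ll\int_{|\xi|\leq C}F_{[0,n)}(|\lambda_1|\xi_1,\dots,|\lambda_d|\xi_d)\,d\xi_1\cdots d\xi_{d-1},\qquad\xi_d=-\sum_{k<d}\xi_k.\]
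With $\alpha_k=1/|\lambda_k|$, this is $\ll2^{-n(d-1)}S_\beta([0,n))$. By Theorem~\ref{main} and the bound $B([0,n))=o(\log n)$, it is $\ll2^{-n(d-1)}n^\eps$. Multiplying by the number of tuples proves the first assertion. The other two follow, the last by taking $-\lambda_2$ in place of $\lambda_2$ to bound the number of representations of each element of the sumset.
\end{proof}

\subsection{Good scales}

From now on the bases are pairwise coprime and, unless stated otherwise, $\alpha=(1,\dots,1)$. Consider the systems of levels in Theorem~\ref{main}. An \emph{obstacle} of \emph{size} $\ell_{b+1}$ is an interval as in \eqref{obstacle}, where $t$ is the order of a $b$-light vector in $\Pi$ and either $t\geq1$ or $t\leq-2\ell_b$. A position is \emph{$\Theta$-good} if it lies in no obstacle of size at least $\Theta$.

\begin{lemma}\label{goodbound}
Let $n$ be $\Theta$-good. Suppose that $J=[0,n)$ with $n>0$, or that $J=[a,n)$ with $n<0$. Then $S_\beta(J)\ll_\Theta1$. Moreover, let $\theta$ have order $t<n$, with $t\geq1$ and $\sum\theta_k\in\Z$ in the first case and $\theta\in\Pi$ in the second. Then $W(\theta;[t,n))\to\infty$ as $n-t\to\infty$, uniformly for fixed $\Theta$.
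\end{lemma}

\begin{proof}
Only levels with $\ell_{b+1}<\Theta$ can be bad, so the first claim follows from Theorem~\ref{main}. For the second, choose $b$ with $2\ell_b\leq n-t\leq3\ell_{b+1}$. If $\theta\in\Pi$, then $\theta$ is not $b$-light because $n$ is good. If $\theta\notin\Pi$, then $t\ll1$, and $\theta$ is not $b$-light by Lemma~\ref{origin}. Now use $e_b\to\infty$.
\end{proof}

\begin{lemma}\label{good}
For every $\delta>0$ there is $\Theta$ with the following property. Let $U\subseteq\TT$ be open with measure at least $\delta$, and let $\eta>0$. For all large $T$, each of the two intervals $\pm[T,(1+\eta)T]$ contains a real $s$ such that $y(s)\in U$ and both $\lfloor s\rfloor$ and $\lceil s\rceil$ are $\Theta$-good.
\end{lemma}

\begin{proof}
The obstacles of size $x=\ell_{b+1}$ in a given system have three properties.
\begin{enumerate}
\item[(O1)] They lie at distance at least $\ell_{b+2}/2$ from $0$, by Lemma~\ref{origin} and (L2).
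\item[(O2)] Those meeting an interval of length $\ell_{b+2}/2$ are covered by $O(1)$ intervals of length $4x$, by Lemma~\ref{comb}.
\item[(O3)] They occupy a proportion $\ll1/x$ of any interval of length at least $x^\kappa$, where in this proof $\kappa=2^{d+2}$.
\end{enumerate}
To see (O3), put $R=x^\kappa$ and $L=\lceil C\log R\rceil$. For large $b$ we have $L\leq\ell_b$. By (D3) and (L1), $b$-light vectors of order $t$ have $R^{o(1)}$ possible patterns $z$ on $[t,t+L)$. Each satisfies $|z|\gg1$ and $|\sum z_ky_k(t)|\ll2^{-L}$. Lemma~\ref{effective} bounds the number of such $t$ in an interval of length $R$ by $R^{1-2^{-d}+o(1)}$, which suffices.

Let $\Gamma$ be a large integer. Call an interval $I$ \emph{clean} if it meets no obstacle of size at least $|I|/\Gamma^2$. Cut a long clean interval $I$ into $\Gamma$ equal parts. Since $\ell_{b+2}/\ell_{b+1}\to\infty$, each system has at most one size in $[|I|/\Gamma^3,|I|/\Gamma^2)$. By (O2), all but $O(1)$ of the parts are clean.

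By (O1), $\pm[T,(1+\eta)T]$ is clean for large $T$. So it contains a clean interval $I$ whose length $R$ is within a factor $\Gamma$ of any large constant we prescribe. Continue cutting until the length is some $R'\in[R^{1/\kappa}/\Gamma,R^{1/\kappa})$. If $\Gamma$ is large enough, the clean parts fill a proportion at least $R^{-1/(2\kappa^2)}$ of $I$. By (O3), the obstacles of size between $R'^{1/\kappa}$ and $R'$ fill a proportion $\ll_\Gamma R^{-1/\kappa^2}$ of $I$. They therefore fill an arbitrarily small proportion of some clean part $I'$.

Again by (O3), the obstacles of size between $\Theta$ and $R'^{1/\kappa}$ fill a proportion $\ll1/\Theta$ of $I'$. Thus, if $\Theta$ is large in terms of $\delta$, all but a proportion $\delta/4$ of the positions in $I'$ are $\Theta$-good. Since $I'$ can be made as long as we like, the equidistribution of $y(s)$ finishes the proof.
\end{proof}

\subsection{Positivity of the main term}

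Let $Y_1,\dots,Y_d\in[0,1]$ be independent, where $Y_k$ has independent base-$r_k$ digits with law $p_k$. Let $\mu_k$ be the law of $Y_k$. Fix a smooth probability density $\chi$ that is supported in $[-1,1]^{d-1}$ and positive at $0$. For $y\in(0,\infty)^d$ and $z\in\R^{d-1}$, put $Z_k=Y_k/y_k$ and
\[G_\varrho(y,z)=\varrho^{1-d}\,\EE\chi\Big(\frac{(Z_k-Z_d-z_k)_{k<d}}{\varrho}\Big),\qquad\mathcal R(y,V)=\int_{|\xi|>2^V}\prod_k|\widehat{\mu_k}(\xi_k/y_k)|\,d\xi.\]
The integral is over $(\xi_1,\dots,\xi_{d-1})$, with $\xi_d=-\sum_{k<d}\xi_k$. If $\mathcal R(y,V)<\infty$, then $G=\lim_{\varrho\to0}G_\varrho$ exists at $y$, and
\begin{equation}\label{tail}
|G(y,z)-G_\varrho(y,z)|\leq2\mathcal R(y,V)+O(2^{dV}\varrho).
\end{equation}

\begin{lemma}\label{mean}
We have $\int_\TT\mathcal R(y,V)\,dy\ll2^{-cV}$ for $V\geq0$.
\end{lemma}

\begin{proof}
Put $\theta_k=\xi_k/y_k$, so that $\theta$ lies in the hyperplane with $\alpha=y$. On vectors of order $-v$, the integrand is at most $F_{[-v,0)}(\theta)$. By Lemma~\ref{local}, these vectors contribute $\ll_\eps2^{\eps v}$. By (D4), they contribute $\ll_\eps2^{\eps v-c\sigma v}$ unless one of them has at most $\sigma v$ digits in $[-v,0)$. By (D3) and Lemma~\ref{ball}, the latter happens for a set of $y$ of measure $\ll(2/\sigma)^{C\sigma v}2^{-v/d}$. Choose $\sigma$ and then $\eps$ small, and sum over $v$.
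\end{proof}

\begin{proposition}\label{positive}
Assume (i) or (ii) of Theorem~\ref{B}, or assume (iii) with uniform $p_k$. Then there is $c_1>0$ such that, for all small $\varrho$, the set $\{y\in\TT\mid G_\varrho(y,0)>c_1\}$ has measure at least $c_1$.
\end{proposition}

\begin{proof}
The variable $Y_k/r_k$ has the law of $Y_k$ conditioned on its first digit being zero. This has two consequences. First, $(x,r_kx)$ meets the support of $\mu_k$ for every small $x>0$. Second, it suffices to prove the proposition with each $y_k$ replaced by $r_k^{i_k}y_k$, for bounded integers $i_k$. Indeed, flowing for a fixed time preserves the measure on $\TT$ and absorbs these factors into leading zeros.

\medskip\noindent\emph{Case (i).} Here $\TT=(\R/\Z)^d$. With positive probability, each $Y_k$ lies in a fixed compact subset of $(x,r_kx)$. For such $Y$ and random $y$, the $Z_k$ are independent with densities bounded below near $x$. So $\int_\TT G_\varrho(y,0)\,dy\gg1$. By Lemma~\ref{mean} and \eqref{tail}, $G_\varrho(\cdot,0)$ converges in $L^1(\TT)$ to a non-zero limit, which suffices.

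\medskip\noindent\emph{Case (iii).} The set $\mathcal E$ of $y\in\TT$ with $r_k^{1/(4d)}\leq y_k\leq r_k^{1-1/(4d)}$ for all $k$ has measure at least $1/2$. Fix a smooth probability density $\chi_0$ on $[1,2]$. Let $\rho_k$ be the periodization of the convolution of $\mu_k$ with a smooth probability density on $[-\varrho,\varrho]$. Put
\[I_\varrho(y)=\int\chi_0(x)\prod_k\rho_k(xy_k)\,dx.\]
The law of $r_kY_k$ is proportional to the periodization of $\mu_k$ on $[0,D_k]$, and $2y_k+1\leq D_k$ on $\mathcal E$. Hence $I_\varrho(y)\ll G_{C\varrho}((y_k/r_k)_k,0)$ on $\mathcal E$. Expanding in Fourier series gives
\[|I_\varrho(y)-1|\leq\sum_{\xi\in\Z^d\setminus\{0\}}\Big|\widehat{\chi_0}\Big(\sum_k\xi_ky_k\Big)\Big|\prod_k|\widehat{\mu_k}(\xi_k)|.\]
By Lemma~\ref{ball}, the integral of the first factor over $\mathcal E$ is at most
\[C_d\big(\max_k|\xi_k|r_k^{1/(4d)}\big)^{-1/d}\leq C_d\prod_{k:\,\xi_k\neq0}\big(|\xi_k|r_k^{1/(4d)}\big)^{-1/d^2},\]
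where $C_d$ depends only on $d$. By \eqref{Lambda}, $\sum_{|\xi|<r_k^j}|\widehat{\mu_k}(\xi)|\leq2\Lambda_k^j$, and $\Lambda_k\leq r_k^{1/(6d^3)}(3+\ln r_k)$. Therefore
\[\int_{\mathcal E}|I_\varrho-1|\leq C_d\Big(\prod_k\Big(1+2\sum_{j\geq1}\Lambda_k^jr_k^{-j/(4d^3)}\Big)-1\Big)\leq\frac18\]
if $r_0(d)$ is large. So $I_\varrho\geq1/2$ on a subset of $\mathcal E$ of measure at least $1/4$.

\medskip\noindent\emph{Case (ii).} We will use numbers that begin with $100\dots0$ in all three bases. The torus $\TT$ projects onto each pair of coordinates. By case (i), we may assume that it has dimension $2$. In the coordinates $\ln y_k$, its tangent space is a plane $\mathfrak g=\omega^\perp$, where $\sum\omega_k=0$ and all $\omega_k\neq0$. Relabel so that $\omega_1>0>\omega_2$, and let $\mathfrak z=\{z\in\R^2\mid\omega_1z_1+\omega_2z_2=0\}$.

We first find positivity somewhere on $\mathfrak z$. For small $x$ and $k=1,2$, choose $Y_k^*$ in the support of $\mu_k$ with $y_k^*:=|\omega_k|Y_k^*/x\in(1,r_k)$, and put $Y_3^*=0$. Complete $(y_1^*,y_2^*)$ to a point $y^*\in\TT$, perturbing $x$ so that $y_3^*\neq1$. At $(Y^*,y^*)$, the function $\omega\cdot Z$ vanishes and has non-zero derivative along $\TT$. Hence
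\[\int_\TT\int_{\mathfrak z}G_\varrho(y,z)\,dz\,dy\gg\varrho^{-1}\int_\TT\PP(|\omega\cdot Z|\leq c\varrho)\,dy\gg1.\]
By Lemma~\ref{mean}, \eqref{tail}, and Fubini's theorem, there are $z^*\in\mathfrak z$ and $c_2>0$ such that the open set
\[U_\varrho=\{y\in\TT\mid G_\varrho(y,z^*)>c_2,\ 1+c_2<y_k<r_k-c_2\text{ for all }k\}\]
has measure at least $c_2$ for all small $\varrho$. Take $\Theta$ from Lemma~\ref{good} with $\delta=c_2$. We now choose, in this order, $p$ and $V$ large, $\varrho$ and $\delta$ small, and $T$ large.

By Lemma~\ref{good}, there is $s\in[-2T,-T]$ with $y(s)\in U_\varrho$ and with $n_0=\lfloor s\rfloor$ a $\Theta$-good position. There are also $\Theta$-good positions $n_1>\cdots>n_p$ with $T/4\leq n_{i-1}-n_i\leq T/2$. Let $u$ range over the disc in $\mathfrak g$ with center $-2^s(z_1^*,z_2^*,0)$ and radius $\delta2^s$. Put
\[y_k=y_k(s)e^{-u_k},\qquad z_k=-2^{-s}(e^{u_k}-e^{u_3})=z_k^*+O(\delta+2^s).\]
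We claim that $\mathcal R(y,V)\leq c_2/5$ for at least half of these $u$. The disc has measure $\gg\delta^22^{-4T}$. By Lemma~\ref{mean}, if $p$ is large, then $\mathcal R(y,pT/5)\leq c_2/10$ on half of it.

For $2^V<|\xi|\leq2^{pT/5}$, put $\theta_k=2^{-s}e^{u_k}\xi_k$. The integrand of $\mathcal R$ is at most $F_{[n_p,n_0)}(\theta)$, and $\theta$ lies in a hyperplane at angle $O(2^{-T})$ to $\Pi$. Inside an $n_i$-cube, the $n_{i-1}$-cubes meeting this hyperplane all meet one of $O(1)$ translates of $\Pi$. Applying Lemma~\ref{goodbound} to the $p$ intervals $[n_i,n_{i-1})$ shows that $\int F_{[n_p,n_0)}^\beta\,d\xi\ll_{\Theta,p}1$ over this range.

If $\theta$ has order $t$, there is $i$ with $V-C\leq n_i-t\leq T$. Also, $\theta$ is within $O(2^{-t-T})$ of a vector in $\Pi$, and passing to that vector changes $W(\,\cdot\,;[t,n_i))$ by $O(1)$. By Lemma~\ref{goodbound} and (D4), $F_{[n_p,n_0)}(\theta)^{1-\beta}$ is uniformly small once $V$ is large. This proves the claim.

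By \eqref{tail} and the continuity of $G_\varrho$, we have $G(y,z)>0$ for these $u$. The equations $Z_k-Z_3=z_k$ say exactly that the three numbers $e^{u_k}(1+q_k(s)Y_k)$ are equal. Moreover, $1+q_k(s)Y_k$ has the law of $r_kY_k$ conditioned on the initial digits $1,0,\dots,0$. Thus $\liminf_{\varrho'\to0}G_{\varrho'}((e^{-u_k}/r_k)_k,0)>0$ for a set of $u\in\mathfrak g$ of positive measure. The proposition follows.
\end{proof}

\subsection{The lower bounds}

\begin{proof}[Proof of Theorems~\ref{B} and~\ref{C}]
For $\tau\in\Z^{d-1}$, put
\[f_n(\tau)=2^{n(d-1)}\,\PP(X_k-X_d=\tau_k\text{ for all }k<d).\]
By Fourier inversion,
\[f_n(\tau)=2^{n(d-1)}\int e\Big(-\sum_{k<d}\tau_k\theta_k\Big)\prod_k\EE e(\theta_kX_k)\,d\theta_1\cdots d\theta_{d-1},\]
where $\theta\in[-1/2,1/2)^d$ and $\sum\theta_k\in\Z$. Suppose $n$ is $\Theta$-good. By Lemma~\ref{goodbound} and (D4), $f_n\ll_\Theta1$, and the contribution of $|\theta|>2^{V-n}$ tends to zero as $V\to\infty$, uniformly in $n$ and $\tau$. Hence
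\begin{equation}\label{equi}
\sup\big\{|f_n(\tau)-f_n(\tau')|\ \big|\ n\text{ is }\Theta\text{-good},\ |\tau-\tau'|\leq2\varrho2^n\big\}\to0\qquad\text{as }\varrho\to0.
\end{equation}

Take $c_1$ from Proposition~\ref{positive} and $\Theta$ from Lemma~\ref{good} with $\delta=c_1$. The set in that proposition is open up to a null set. So for small $\varrho$, any $\eta>0$, and all large $T$, there is $s\in[T,(1+\eta)T]$ such that $n=\lceil s\rceil$ is $\Theta$-good and $G_\varrho(y(s),0)>c_1$.

The integer $\lfloor2^sY_k/y_k(s)\rfloor$ has the law of $X_k$ conditioned on at most one leading zero. Thus $f_n(\tau)\gg1$ for some $|\tau|\leq2\varrho2^n$, with a constant independent of $\varrho$. For a sufficiently small fixed $\varrho$, \eqref{equi} gives $f_n(0)\asymp1$. That is,
\begin{equation}\label{final}
\PP(X_1=\cdots=X_d)\asymp2^{-n(d-1)},
\end{equation}
with constants independent of $\eta$ and $T$.

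For uniform $p_k$, \eqref{final} says that $|A_1\cap\cdots\cap A_d\cap[0,N)|\asymp N^\gamma$ for $N=\min_kq_k(n)$. Letting $\eta\to0$ slowly gives the sequence $N_j$ in Theorem~\ref{B}. If $d=2$, then \eqref{equi} also holds for $\tau\mapsto2^n\PP(X_1+X_2=\tau)$, since $|\varphi_2|$ is even. The maximum of this function is at least $1/2$, so it is positive on $\gg2^n$ consecutive integers. This completes the proof of Theorem~\ref{B}.

For Theorem~\ref{C}, put $M_k=\lceil D_k/2\rceil$; the hypothesis forces $M_k\geq2$. Let $p_k$ be the convolution of the uniform vector on $\{0,\dots,M_k-1\}$ with itself. Its support contains $0$ and $1$ and lies in $[0,D_k)$. Parseval's identity gives $\Lambda_k=r_k/M_k$, so $\sum_k\kappa(p_k)\leq\kappa:=\sum_k\log\Lambda_k/\log r_k<1$. Case (i) or (ii) applies, and \eqref{final} holds for infinitely many $n$. By \eqref{Lambda}, a single integer contributes $\ll2^{n(\kappa-d)}$ to that probability. Hence there are $\gg2^{n(1-\kappa)}$ integers below $2^n$ with the required digits.
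\end{proof}

\section{Open directions}\label{s6}

\subsection{The full range of dimensions}

We bound the Fourier integral in absolute value, and this is why $\ell^1$-codimensions appear. Reaching Graham's triple seems to require cancellation among the frequencies with many digits.

\begin{question}
Do Theorems~\ref{A} and~\ref{B} hold with the hypothesis $\sum_k\kappa(A_k)<1$ replaced by $\gamma>0$?
\end{question}

\subsection{Four or more small bases}

Conditions (i)--(iii) are used only in Proposition~\ref{positive}. Schanuel's conjecture implies (i) for all pairwise coprime bases.

\begin{question}
Can Theorem~\ref{C} be proved unconditionally for $d\geq4$?
\end{question}

\subsection{The remaining logarithm}

Nazarov, Peres, and Shmerkin \cite{NPS} showed that some rescaled convolutions of Cantor measures in independent bases are singular even though the dimensions sum to more than one. This suggests that an unbounded factor is needed in Theorem~\ref{A}.

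\begin{question}
What is the slowest-growing function that can replace $(\log N)^\eps$ in Theorem~\ref{A}?
\end{question}

\begin{thebibliography}{EGRS}
\bibitem[BW]{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. 442 (1993).
\bibitem[BC]{BC} T. F. Bloom and E. Croot, \emph{Integers with small digits in multiple bases}, arXiv:2509.02835.
\bibitem[CVY]{CVY} S. Chow, P. P. Varj\'u, and H. Yu, \emph{Counting rationals and diophantine approximation in missing-digit Cantor sets}, arXiv:2402.18395.
\bibitem[CS]{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv:2409.04608.
\bibitem[CMS]{CMS} E. Croot, H. Mousavi, and M. Schmidt, \emph{On a conjecture of Graham on the $p$-divisibility of central binomial coefficients}, Mathematika 70 (2024).
\bibitem[EGRS]{EGRS} P. Erd\H os, R. L. Graham, I. Z. Ruzsa, and E. G. Straus, \emph{On the prime factors of $\binom{2n}{n}$}, Math. Comp. 29 (1975).
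\bibitem[Ev]{Ev} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. 53 (1984).
\bibitem[EF]{EF} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. 177 (2013); arXiv:1008.2340.
\bibitem[GMR]{GMR} D. Glasscock, J. Moreira, and F. K. Richter, \emph{Additive and geometric transversality of fractal sets in the integers}, arXiv:2007.05480.
\bibitem[HS]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem[Ma]{Ma} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. 217 (2019).
\bibitem[NPS]{NPS} F. Nazarov, Y. Peres, and P. Shmerkin, \emph{Convolutions of Cantor measures without resonance}, Israel J. Math. 187 (2012).
\bibitem[PSS]{PSS} Y. Peres, W. Schlag, and B. Solomyak, \emph{Sixty years of Bernoulli convolutions}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000.
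\bibitem[Po]{Po} C. Pomerance, \emph{Divisors of the middle binomial coefficient}, Amer. Math. Monthly 122 (2015).
\bibitem[SS]{SS} H. G. Senge and E. G. Straus, \emph{PV-numbers and sets of multiplicity}, Period. Math. Hungar. 3 (1973).
\bibitem[Sh]{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
\bibitem[St]{St} C. L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. 319 (1980).
\bibitem[Wu]{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).
\bibitem[Yu]{Yu} H. Yu, \emph{Missing digits points near manifolds}, arXiv:2309.00130.
\end{thebibliography}

\end{document}
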